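\documentclass[11pt,leqno]{amsart}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\adm}{\mathrm{adm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[Wave operators for water waves]{The $L^p$ boundedness of wave operators for water waves over a variable bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the Dirichlet--Neumann operator of a fluid at rest with free surface $\R^n$, $n\geq1$, and let $H=(g-\sigma\Delta)^{1/2}G(g-\sigma\Delta)^{1/2}$ be the operator governing linear water waves. Dispersive estimates for $e^{it\sqrt H}$ are known when the bottom is flat or absent. By estimating their integral kernels, we show that the wave operators comparing $H$ with the flat case are bounded on $L^p(\R^n)$ for all $1\leq p\leq\infty$. The bottom need only stay away from the surface and approach a constant depth at the rate $|x|^{-2n-2-}$. In infinite depth, any compact submerged obstacle is allowed. There is no smallness, regularity or spectral assumption, and trapped modes may be present. Consequently the flat dispersive and Strichartz estimates hold, without loss, on the orthogonal complement of finitely many trapped modes.
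\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n\times(-\infty,0)$ be an open set filled by an ideal fluid at rest, with free surface $\{z=0\}$. The physical cases are $n=1,2$. For small irrotational waves, the surface elevation $\zeta$ and the trace $\psi$ of the velocity potential solve
\begin{equation}\label{ww}
\partial_t\zeta=G\psi,\qquad \partial_t\psi=-(g-\sigma\Delta)\zeta,
\end{equation}
see \cite{Lan}. Gravity $g\geq0$ and surface tension $\sigma\geq0$ are not both zero. The Dirichlet--Neumann operator $G$ is defined by the quadratic form
\begin{equation}\label{Q}
Q_\Omega(\psi)=\inf\Big\{\int_\Omega|\nabla_{x,z}\phi|^2\,dx\,dz\ :\ \phi\in H^1_{loc}(\Omega),\ \phi|_{z=0}=\psi\Big\}
\end{equation}
on $H^{1/2}(\R^n)$. Our domains contain a layer $\R^n\times(-a,0)$, so competitors of finite energy have a trace. As in \cite{ABZ1}, the variational definition requires no regularity of the bottom.

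Put $\Lambda=(g-\sigma\Delta)^{1/2}$ and let $H=\Lambda G\Lambda$ be the operator with form $Q_\Omega(\Lambda f)$. Then \eqref{ww} gives $(\partial_t^2+H)\Lambda\zeta=0$. For the flat domain $\Omega_0=\R^n\times(-h,0)$, $0<h\leq\infty$, this operator is the Fourier multiplier
$$
H_0=E(|D|),\qquad E(r)=(g+\sigma r^2)\,r\tanh(hr),
$$
where $\tanh(hr)=1$ if $h=\infty$. The wave operators are $W_\pm=s\text{-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$. When they exist and are complete,
\begin{equation}\label{intertwine}
F(H)P_{ac}=W_\pm F(H_0)W_\pm^*,\qquad F(H_0)=W_\pm^*F(H)W_\pm
\end{equation}
for bounded Borel functions $F$, with $P_{ac}$ the projection onto the absolutely continuous subspace of $H$. Eigenfunctions of $H$ are called trapped modes. Their eigenvalues are embedded in the continuous spectrum, and McIver \cite{McI} showed that submerged obstacles can support them.

The decay of $e^{it\sqrt{H_0}}$ is well understood; see M\'esognon-Gireau \cite{MG}, Deneke, Dufera and Tesfahun \cite{DDT}, and Melinand \cite{Mel}. It underlies the global theory of small three-dimensional waves in infinite depth \cite{GMS,IPT} and over a flat bottom \cite{Wang}. Less is known in other geometries. Alazard, Burq and Zuily \cite{ABZ2} allow arbitrary bottoms in their Strichartz estimates, but these are local in time. Eigenfunction expansions in $L^2$ were developed by Beale \cite{Beale} and by Hazard and Loret \cite{HL}. Recently Maity, Ocqueteau and Tucsnak \cite{MOT} proved algebraic local energy decay for a partially immersed body in deep water with $n=1$. We know of no global $L^1\to L^\infty$ estimate in the literature for a bottom that is not flat, even a small and smooth one.

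For Schr\"odinger operators, such estimates follow from the $L^p$ theory of wave operators begun by Yajima \cite{Yaj1}. That theory now covers scaling-critical potentials \cite{BS}, threshold singularities including the endpoints $p=1,\infty$ \cite{GG,CMY1,CMY2}, and higher order operators \cite{EG,CSWY}. These results concern multiplicative potentials and do not apply to $H-H_0$, which is nonlocal and is not given by a formula. Our main result solves the $L^p$ problem for water waves. A kernel $K(x,y)$ is called admissible if
$$
\|K\|_{\adm}:=\sup_x\int_{\R^n}|K(x,y)|\,dy+\sup_y\int_{\R^n}|K(x,y)|\,dx<\infty .
$$

\begin{theorem}\label{thm:main}
Let $n\geq1$ and assume one of the following.
\begin{enumerate}
\item[(F)] $h<\infty$, and there are $0<a<h$, $C_0>0$ and $\beta>2n+2$ such that
$$
\{-h_-(x)<z<0\}\subset\Omega\subset\{-h_+(x)<z<0\},
$$
where $h_-(x)=\max(a,h-C_0\la x\ra^{-\beta})$ and $h_+(x)=h+C_0\la x\ra^{-\beta}$.
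\item[(I)] $h=\infty$, and $\Omega_0\setminus\Omega$ is a compact subset of $\Omega_0$.
\end{enumerate}
Then:
\begin{enumerate}[i)]
\item The wave operators exist and are complete. The operator $H$ has no singular continuous spectrum, and its eigenvalues are positive and of finite total multiplicity.
\item $W_\pm-I$ has a smooth integral kernel, which is admissible together with all of its derivatives.
\item $W_\pm$ and $W_\pm^*$ extend to bounded operators on $W^{k,p}(\R^n)$ for all integers $k\geq0$ and all $1\leq p\leq\infty$.
\end{enumerate}
\end{theorem}

The bottom may be large, may have overhangs and cusps, and may be accompanied by submerged bodies. By \eqref{intertwine},
\begin{equation}\label{transfer}
\|F(H)P_{ac}\|_{W^{k,p}\to W^{l,q}}\approx\|F(H_0)\|_{W^{k,p}\to W^{l,q}}
\end{equation}
for all $k,l\geq0$ and $1\leq p,q\leq\infty$, with constants independent of $F$. Thus the decay rates are exactly those of the flat problem, with or without surface tension. For gravity waves they read as follows.

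\begin{corollary}\label{cor:disp}
Assume (F) or (I), and let $\sigma=0$.
\begin{enumerate}[i)]
\item Let $\gamma=\frac13$ if $n=1$ and $h<\infty$, and $\gamma=\frac n2$ otherwise. For $|t|\geq1$,
$$
\|e^{it\sqrt H}P_{ac}f\|_{L^\infty}\les|t|^{-\gamma}\|f\|_{W^{n,1}}.
$$
\item If $n\geq2$, $2<q\leq\infty$ and $\frac2q+\frac nr=\frac n2$, then
$$
\|e^{it\sqrt H}P_{ac}f\|_{L^q(\R;L^r(\R^n))}\les\|f\|_{H^{3/(2q)}}.
$$
\end{enumerate}
\end{corollary}

The constants depend on $\Omega$. We do not claim that the exponent $2n+2$ is optimal, and we do not treat bodies that pierce the surface.

The method comes from the work of Goldberg and Green \cite{GG} on $-\Delta+V$ with a zero energy eigenvalue. They integrate in the spectral parameter first, obtain a pointwise kernel bound concentrated near $|x|=|y|$, and test it for admissibility. They also show that the cancellation $\int V\phi\,dx=0$ for eigenfunctions $\phi$ improves the kernel and enlarges the range of $p$. For water waves a cancellation of this kind is automatic, because a constant velocity potential does not feel the bottom. It occurs on both sides of the perturbation, and it is strong enough to give both endpoints even when $n=1,2$. A second cancellation, on a sphere of frequencies, removes the pole created by a trapped mode.

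Section~\ref{sec:notrap} factors $H-H_0$ and bounds the kernel of $W_\pm-I$ when there are no trapped modes. Section~\ref{sec:trap} treats trapped modes and ends with the proof of Theorem~\ref{thm:main}. Two integral estimates used along the way are proved in Section~\ref{sec:int}, and Corollary~\ref{cor:disp} is proved in Section~\ref{sec:disp}.

\section{No trapped modes}\label{sec:notrap}

We use the unitary Fourier transform and inner products linear in the first argument. For a function $F$ on $\R^n\setminus\{0\}$ or $(0,\infty)$ with values in a Banach space, and $L>0$, let $\|F\|_{\gamma,L}$ be the $C^\gamma$ norm of $F(L\xi)$ on $\frac12\leq|\xi|\leq2$. Fix smooth functions $\chi,\tilde\chi$ supported in $[\frac12,2]$ and $[\frac14,4]$ respectively, with $\tilde\chi=1$ on $[\frac12,2]$ and $\sum_L\chi(r/L)=1$ for $r>0$. Sums over $J$ and $L$ run over $2^{\mathbb Z}$. Until Section~\ref{sec:disp}, all that we use about $E$, apart from Lemma~\ref{lem:factor}, is
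\begin{equation}\label{E}
0<E(r)\leq rE'(r),\qquad |r^jE^{(j)}(r)|\les_j E(r).
\end{equation}
In particular $E(r)/r$ is nondecreasing and $E(2r)\approx E(r)$.

We begin with the structure of the perturbation.

\begin{lemma}\label{lem:factor}
Assume (F) or (I). There are a Hilbert space $\cH$, a bounded self-adjoint operator $M$ on $\cH$, a noninteger $\alpha>\frac n2$, a constant $c>0$, and a function $\theta_0:\R^n\setminus\{0\}\to\cH$ with
\begin{equation}\label{theta0}
\|\theta_0\|_{\alpha+1,L}\les E(L)^{1/2}e^{-cL},\qquad L>0,
\end{equation}
such that $Tf=\int\theta_0(\xi)\hat f(\xi)\,d\xi$ is an injective Hilbert--Schmidt operator from $L^2(\R^n)$ to $\cH$, and
$$
H=H_0+T^*MT,\qquad H\geq cH_0 .
$$
\end{lemma}

\begin{proof}
Write $Q_0=Q_{\Omega_0}$ and $\nabla=\nabla_{x,z}$. Let $\kappa(z,r)=\cosh((z+h)r)/\cosh(hr)$ if $h<\infty$, and $\kappa(z,r)=e^{zr}$ if $h=\infty$. Put $\phi_0=\kappa(z,|D|)\psi$. By Plancherel's theorem in $x$ and integration by parts in $z$, $\nabla\phi_0$ is orthogonal in $L^2(\Omega_0)$ to $\nabla\phi_1$ whenever $\phi_1$ has finite energy and zero trace. So $\phi_0$ is the minimizer for $Q_0(\psi)$.

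For a real symmetric matrix field $P$ on $\Omega_0$, let $Q^P(\psi)$ be the infimum of $\int_{\Omega_0}(I+P)\nabla\phi\cdot\nabla\bar\phi$ over $\phi$ with trace $\psi$. We claim that
\begin{equation}\label{sandwich}
Q^{P_-}\leq Q_\Omega\leq Q^{P_+},\qquad I+P_\pm\geq c_1>0,\qquad|P_\pm|\les w^2,
\end{equation}
for suitable $P_\pm$, where $w(x,z)=\la x\ra^{-\beta/2}\mathbf 1_Z(z)$ and $Z\subset[-h,0)$ is a compact interval.

In case (F), restricting competitors shows that $Q_\Omega$ is monotone in $\Omega$. Hence it lies between the forms of the domains $\{-h_\pm(x)<z<0\}$. Map $\Omega_0$ onto these domains by maps $\Phi_\pm$ that preserve $x$, are the identity for $z\geq-a/2$, and are affine in $z$ below that level. Since $h_\pm\geq a$ and $|h_\pm-h|+|\nabla h_\pm|\les\la x\ra^{-\beta}$, these maps are bi-Lipschitz, and $|D\Phi_\pm-I|\les w^2$ with $Z=[-h,-a/2]$. A change of variables gives \eqref{sandwich} with
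$$
I+P_\pm=(\det D\Phi_\pm)(D\Phi_\pm)^{-1}(D\Phi_\pm)^{-T}.
$$

In case (I), take $\beta=2n+3$ and $P_+=0$. Choose open boxes with $\Omega_0\setminus\Omega\subset\mathcal O_1\Subset\mathcal O_2\Subset\Omega_0$. The collar $\mathcal O_2\setminus\overline{\mathcal O_1}$ is a connected Lipschitz domain. By the Poincar\'e inequality and the extension theorem, a competitor $\phi$ for $Q_\Omega$ has an extension $\tilde\phi$ from the exterior of $\mathcal O_1$ to $\Omega_0$ with
$$
\int_{\mathcal O_2}|\nabla\tilde\phi|^2\leq C_1\int_{\mathcal O_2\setminus\overline{\mathcal O_1}}|\nabla\phi|^2 .
$$
This gives \eqref{sandwich} with $P_-=(C_1^{-1}-1)\mathbf 1_{\mathcal O_2}I$.

It follows at once that $Q_\Omega\geq c_1Q_0$. Using $\phi_0$ as a competitor gives $Q^{P_+}(\psi)\leq Q_0(\psi)+C\|w\nabla\phi_0\|_2^2$. For the opposite bound, write a competitor as $\phi=\phi_0+\phi_1$. By orthogonality,
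\begin{align*}
\int(I+P_-)\nabla\phi\cdot\nabla\bar\phi
&\geq Q_0(\psi)+\int P_-\nabla\phi_0\cdot\nabla\bar\phi_0-2\|P_-\nabla\phi_0\|_2\|\nabla\phi_1\|_2+c_1\|\nabla\phi_1\|_2^2\\
&\geq Q_0(\psi)-C\|w\nabla\phi_0\|_2^2 .
\end{align*}
Therefore
\begin{equation}\label{formbound}
|Q_\Omega(\psi)-Q_0(\psi)|\les\|w\nabla\phi_0\|_2^2 .
\end{equation}

Now take $\psi=\Lambda f$ and $\cH=L^2(\R^n\times Z;\mathbb C^{n+1})$. Then $w\nabla\phi_0=Tf$, where
\begin{align*}
\theta_0(\xi)(x,z)&=(2\pi)^{-n/2}\la x\ra^{-\beta/2}e^{ix\cdot\xi}m(z,\xi),\\
m(z,\xi)&=(g+\sigma|\xi|^2)^{1/2}\big(i\xi\,\kappa(z,|\xi|),\ \partial_z\kappa(z,|\xi|)\big).
\end{align*}
Since $Z$ is at a positive distance from $0$, there is $c_2>0$ such that, for $z\in Z$ and every multi-index $\mu$,
$$
|\xi|^{|\mu|}|\partial_\xi^\mu m(z,\xi)|\les(g+\sigma|\xi|^2)^{1/2}|\xi|e^{-2c_2|\xi|}\les E(|\xi|)^{1/2}e^{-c_2|\xi|}.
$$
The map $\xi\mapsto\la x\ra^{-\beta/2}e^{ix\cdot\xi}$ belongs to $C^\gamma(\R^n;L^2_x)$ for $\gamma<(\beta-n)/2$. As $\beta>2n+2$, we may choose $\gamma=\alpha+1$ with $\alpha>\frac n2$, and \eqref{theta0} follows. In particular $\theta_0\in L^2(\R^n;\cH)$, so $T$ is Hilbert--Schmidt. It is injective because $m(z,\xi)\neq0$ for $\xi\neq0$.

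Finally, $Q_\Omega(\psi)$ is a quadratic form: it is the squared distance from the gradient of any finite energy extension of $\psi$ to the subspace of gradients of functions with zero trace. By \eqref{formbound} and polarization, $Q_\Omega(\Lambda f)-Q_0(\Lambda f)=\la MTf,Tf\ra$ for a bounded self-adjoint $M$. So $Q_\Omega(\Lambda f)$ is closed on the form domain of $H_0$, and $H=H_0+T^*MT$.
\end{proof}

\begin{rmk}
Up to a constant, $\theta_0(\xi)$ is $T$ applied to the plane wave $e^{ix\cdot\xi}$. The factor $E(L)^{1/2}$ in \eqref{theta0} records that $T$ annihilates constants. It plays the role of the condition $\int V\phi\,dx=0$ in \cite{GG}.
\end{rmk}

Let $R_0(\tau)=(H_0-\tau)^{-1}$ and $R(\tau)=(H-\tau)^{-1}$. Since $\widehat{T^*F}(\xi)=\la F,\theta_0(\xi)\ra$, we have
$$
\cB(\tau):=TR_0(\tau)T^*=\int_0^\infty\frac{\rho(r)}{E(r)-\tau}\,dr,
$$
where
$$
\rho(r)=r^{n-1}\int_{S^{n-1}}\la\,\cdot\,,\theta_0(r\omega)\ra\,\theta_0(r\omega)\,d\omega\geq0.
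$$

\begin{lemma}\label{lem:B}
The function $\cB$ and its derivative extend continuously in operator norm from $\operatorname{Im}\tau>0$ to the half-line $\tau>0$. The operators $B(\lambda)=\cB(E(\lambda)+i0)$ are compact, and
$$
\operatorname{Im}B(\lambda)=\frac{\pi\rho(\lambda)}{E'(\lambda)},\qquad\sup_{L>0}\|B\|_{\alpha+1,L}<\infty .
$$
In norm, $B(\lambda)\to0$ as $\lambda\to\infty$, and $B(\lambda)\to B_0=\int_0^\infty\rho(r)E(r)^{-1}dr$ as $\lambda\to0$.
\end{lemma}

The main pointwise estimate is the counterpart of Lemma~2.2 of \cite{GG}. Let $q(r,\lambda)=(r-\lambda)/(E(r)-E(\lambda))$, which is smooth and positive on $(0,\infty)^2$. For $\eps>0$ set
$$
k^\eps_{J,L}(x,y)=\iint_{\R^{2n}}e^{ix\cdot\xi-iy\cdot\eta}\,\frac{q(|\xi|,|\eta|)}{|\xi|-|\eta|-i\eps}\,\tilde\chi(|\xi|/J)\tilde\chi(|\eta|/L)\,d\xi\,d\eta .
$$

\begin{lemma}\label{lem:k}
The limit $k_{J,L}=\lim_{\eps\to0^+}k^\eps_{J,L}$ exists pointwise. For every $N$, uniformly in $\eps$, $J$ and $L$,
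$$
|k^\eps_{J,L}(x,y)|\les\frac{J^nL^n}{E(J)+E(L)}
\begin{cases}
\la Lx\ra^{\frac{1-n}2}\la Ly\ra^{\frac{1-n}2}\la L|x|-L|y|\ra^{-N}&\text{if }\frac1{32}\leq\frac JL\leq32,\\[3pt]
\la Jx\ra^{-N}\la Ly\ra^{-N}&\text{otherwise.}
\end{cases}
$$
Consequently $\|k_{J,L}\|_{\adm}\les(J^n+L^n)/(E(J)+E(L))$.
\end{lemma}

Lemmas~\ref{lem:B} and~\ref{lem:k} are proved in Section~\ref{sec:int}. Put $A(\lambda)=I+B(\lambda)M$, and let $\cN$ be the set of $\lambda>0$ for which $A(\lambda)$ is not invertible. We will see in Lemma~\ref{lem:canc} that $E(\cN)$ is the set of eigenvalues of $H$. For $|\xi|\notin\cN$ define
$$
\theta(\xi)=MA(|\xi|)^{-1}\theta_0(\xi).
$$

\begin{lemma}\label{lem:ends}
The set $\cN$ is a compact subset of $(0,\infty)$. For all sufficiently small and all sufficiently large $L$,
\begin{equation}\label{theta}
\|\theta\|_{\alpha,L}\les E(L)^{1/2}e^{-cL}.
\end{equation}
If $\cN$ is empty, then \eqref{theta} holds for all $L>0$.
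\end{lemma}

\begin{proof}
By \eqref{theta0}, $Y=TH_0^{-1/2}$ extends to a Hilbert--Schmidt operator, and $B_0=YY^*$. Apply the inequality $H\geq cH_0$ to $H_0^{-1/2}f$, with $\hat f$ compactly supported away from the origin. This gives $I+Y^*MY\geq c$. Hence $I+Y^*MY$ is invertible, and so is $I+YY^*M=I+B_0M$.

By Lemma~\ref{lem:B}, $A(\lambda)^{-1}$ therefore exists and is uniformly bounded for small and for large $\lambda$. As $\cN$ is closed in $(0,\infty)$, it is compact. A uniform bound for $A^{-1}$ and a uniform bound for $\|A\|_{\alpha,L}$ give a uniform bound for $\|A^{-1}\|_{\alpha,L}$. Now \eqref{theta} follows from \eqref{theta0}. If $\cN$ is empty, continuity bounds $A^{-1}$ on the remaining compact interval.
\end{proof}

The operator $T^*MT$ is of trace class. By the Kato--Rosenblum theorem \cite[Theorem XI.8]{RS3}, the wave operators exist and are complete. The next proposition bounds them when there are no trapped modes, and is stated so that it can be used again in Section~\ref{sec:trap}.

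\begin{prop}\label{prop:kernel}
Suppose that $\cN$ is finite and that $\theta$ extends to $\R^n\setminus\{0\}$ so that \eqref{theta} holds for all $L>0$. Then $W_\pm-I$ has a smooth kernel, which is admissible together with all of its derivatives.
\end{prop}

\begin{proof}
Since $H$ and $H_0$ commute with complex conjugation, $W_+f=\overline{W_-\bar f}$, and it suffices to treat $W_-$. Take $\hat f,\hat\varphi\in C_c^\infty(\R^n\setminus\{0\})$ with $|\eta|\notin\cN$ for $\eta$ in the support of $\hat f$. Such functions are dense in $L^2$. Writing $W_-$ as an Abel limit,
\begin{align*}
W_-f-f&=-\lim_{\eps\to0^+}i\int_{-\infty}^0e^{\eps t}e^{itH}T^*MTe^{-itH_0}f\,dt\\
&=-\lim_{\eps\to0^+}\int_{\R^n}R(E(|\eta|)+i\eps)T^*M\theta_0(\eta)\hat f(\eta)\,d\eta .
\end{align*}
The resolvent identity gives $R(\tau)T^*M(I+\cB(\tau)M)=R_0(\tau)T^*M$. By Lemma~\ref{lem:B},
$$
M\big(I+\cB(E(|\eta|)+i\eps)M\big)^{-1}\theta_0(\eta)\to\theta(\eta)
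$$
uniformly on the support of $\hat f$.

Pair with $\varphi$ and use polar coordinates $\xi=r\omega$ for its frequency variable. The density in $r$ is H\"older continuous and compactly supported, so the Plemelj--Privalov theorem stated in Section~\ref{sec:int} applies. It shows that $TR_0(E(|\eta|)-i\eps)\varphi$ stays bounded, and that $(E(r)-E(\lambda)-i\eps)^{-1}$ and $q(r,\lambda)(r-\lambda-i\eps)^{-1}$ have the same limit against such densities, locally uniformly in $\lambda$. Thus
\begin{equation}\label{stat}
\la(W_--I)f,\varphi\ra=-\lim_{\eps\to0^+}\iint\frac{q(|\xi|,|\eta|)\la\theta(\eta),\theta_0(\xi)\ra}{|\xi|-|\eta|-i\eps}\,\hat f(\eta)\overline{\hat\varphi(\xi)}\,d\xi\,d\eta .
\end{equation}

We next write the numerator as a superposition of translations, a device familiar from \cite{Yaj1,BS}. A compactly supported $\cH$-valued $C^\alpha$ function lies in $H^s$ for $\frac n2<s<\alpha$. By Plancherel's theorem and the Cauchy--Schwarz inequality, its Fourier transform is integrable. The $L^1$ norm of the Fourier transform is invariant under dilation of the function. So \eqref{theta0} and \eqref{theta} give
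$$
\chi(|\xi|/J)\theta_0(\xi)=\int e^{iu\cdot\xi}\Theta_{0,J}(u)\,du,\qquad
\chi(|\eta|/L)\theta(\eta)=\int e^{iv\cdot\eta}\Theta_L(v)\,dv,
$$
with
\begin{equation}\label{wiener}
\|\Theta_{0,J}\|_{L^1(\R^n;\cH)}\les E(J)^{1/2}e^{-cJ},\qquad\|\Theta_L\|_{L^1(\R^n;\cH)}\les E(L)^{1/2}e^{-cL}.
\end{equation}
Insert the two partitions of unity in \eqref{stat}. Only finitely many terms are nonzero. Since $k^\eps_{J,L}$ is bounded uniformly in $\eps$, Fubini's theorem and dominated convergence show that the $(J,L)$ term is $\iint K_{J,L}(x,y)f(y)\overline{\varphi(x)}\,dx\,dy$, where
$$
K_{J,L}(x,y)=-(2\pi)^{-n}\iint\la\Theta_L(v),\Theta_{0,J}(u)\ra\,k_{J,L}(x-u,y-v)\,du\,dv .
$$

The norm $\|\cdot\|_{\adm}$ is invariant under translation of either variable. Because $E(r)/r$ is nondecreasing,
$$
\frac{E(J)^{1/2}E(L)^{1/2}}{E(J)+E(L)}\leq\min\Big(\frac JL,\frac LJ\Big)^{1/2}.
$$
Also, $K_{J,L}$ has Fourier support in $\{|\xi|\leq4J,\ |\eta|\leq4L\}$, so it is reproduced by convolution with a product of Schwartz functions at these two scales. Hence each derivative in $x$ or $y$ costs a factor $J$ or $L$. Combining these facts with Lemma~\ref{lem:k} and \eqref{wiener},
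\begin{multline*}
\|\partial_x^\mu\partial_y^{\mu'}K_{J,L}\|_{\adm}+\|\partial_x^\mu\partial_y^{\mu'}K_{J,L}\|_{L^\infty}\\
\les\min\Big(\frac JL,\frac LJ\Big)^{1/2}J^{|\mu|}L^{|\mu'|}(J^n+L^n+J^nL^n)e^{-c(J+L)}.
\end{multline*}
Summing first over the smaller of $J$ and $L$ leaves at most a multiple of
$$
\sum_JJ^n\la J\ra^{n+|\mu|+|\mu'|}e^{-cJ}<\infty .
$$
So $K=\sum_{J,L}K_{J,L}$ is smooth, and it and all its derivatives are admissible. By Schur's test it defines a bounded operator on $L^2$. This operator agrees with $W_--I$ on a dense set of pairs $f,\varphi$, and hence everywhere.
\end{proof}

\section{The case of trapped modes}\label{sec:trap}

Near a point of $\cN$ the operator $A(\lambda)^{-1}$ is unbounded. We show that $\theta$ remains regular.

\begin{prop}\label{prop:trap}
The set $\cN$ is finite, and $\theta$ extends to $\R^n\setminus\{0\}$ so that \eqref{theta} holds for all $L>0$.
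\end{prop}

The reason is the following cancellation. The vanishing on the sphere goes back to Agmon \cite{Ag}.

\begin{lemma}\label{lem:canc}
Let $\lambda_0>0$, and let $S$ be the orthogonal projection onto the finite-dimensional space $\ker A(\lambda_0)^*$.
\begin{enumerate}[i)]
\item $S\theta_0(\xi)=0$ whenever $|\xi|=\lambda_0$.
\item If $0\neq U\in\ker A(\lambda_0)$ and $F=MU$, then $SF=F$ and $\la B'(\lambda_0)F,F\ra>0$.
\item $T$ maps $\ker(H-E(\lambda_0))$ bijectively onto $\ker A(\lambda_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $B=B(\lambda_0)$ and $E_0=E(\lambda_0)$. If $F\in\ker A(\lambda_0)^*$, then $F=-MB^*F$, so $\la BF,F\ra=-\la MB^*F,B^*F\ra$ is real. By Lemma~\ref{lem:B},
$$
0=\la\rho(\lambda_0)F,F\ra=\lambda_0^{n-1}\int_{S^{n-1}}|\la F,\theta_0(\lambda_0\omega)\ra|^2\,d\omega .
$$
As $\theta_0$ is continuous, this proves i).

In ii) we have $BF=-U$, so $\la BF,F\ra=-\la U,MU\ra$ is real. As before, $\la F,\theta_0(\xi)\ra=0$ for $|\xi|=\lambda_0$. Hence $\rho(\lambda_0)F=0$ and $B^*F=BF=-U$. It follows that $A(\lambda_0)^*F=F-MU=0$, that is, $SF=F$. Since $\theta_0$ is $C^1$, the formula
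$$
\hat\phi(\xi)=-\frac{\la F,\theta_0(\xi)\ra}{E(|\xi|)-E_0}
$$
defines a function $\phi\in L^2$. By dominated convergence, $T\phi=-BF=U$, so $\phi\neq0$. Dominated convergence also gives
$$
\la B'(\lambda_0)F,F\ra=E'(\lambda_0)\lim_{\eps\to0^+}\int\frac{|\la F,\theta_0(\xi)\ra|^2}{(E(|\xi|)-E_0-i\eps)^2}\,d\xi=E'(\lambda_0)\|\phi\|_2^2>0 .
$$

The same function satisfies $(H_0-E_0)\phi=-T^*F=-T^*MT\phi$, which proves the surjectivity in iii). Conversely, if $H\phi=E_0\phi$, then
$$
R_0(E_0+i\eps)T^*MT\phi=-R_0(E_0+i\eps)(H_0-E_0)\phi\to-\phi\quad\text{in }L^2,
$$
because $H_0$ has no eigenvalues. Applying $T$ gives $A(\lambda_0)T\phi=0$. Finally, $T$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trap}]
Fix $\lambda_0\in\cN$ and let $S$ be as in Lemma~\ref{lem:canc}. In the spirit of the inversion procedure of Jensen and Nenciu \cite{JN}, we rescale the degenerate directions. For $\lambda\neq\lambda_0$ put
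$$
\Pi(\lambda)=I-S+(\lambda-\lambda_0)^{-1}S,\qquad\tilde A(\lambda)=\Pi(\lambda)A(\lambda),\qquad\tilde\theta(\xi)=\Pi(|\xi|)\theta_0(\xi).
$$
We have $SA(\lambda_0)=0$, and $S\theta_0(\lambda_0\omega)=0$ for $|\omega|=1$. With $\lambda_s=\lambda_0+s(\lambda-\lambda_0)$, Taylor's formula gives
\begin{align*}
\tilde A(\lambda)&=(I-S)A(\lambda)+\int_0^1SB'(\lambda_s)M\,ds,\\
\tilde\theta(\lambda\omega)&=(I-S)\theta_0(\lambda\omega)+\int_0^1S(\omega\cdot\nabla\theta_0)(\lambda_s\omega)\,ds .
\end{align*}
Since $B$ and $\theta_0$ are $C^{\alpha+1}$, the functions $\tilde A$ and $\tilde\theta$ extend as $C^\alpha$ functions across $\lambda=\lambda_0$.

The operator $\tilde A(\lambda_0)=A(\lambda_0)+SB'(\lambda_0)M$ is a compact perturbation of the identity, and its two summands have orthogonal ranges. If it annihilates $U$, then $A(\lambda_0)U=0$ and $SB'(\lambda_0)MU=0$. By Lemma~\ref{lem:canc} ii), this forces $U=0$. So $\tilde A(\lambda)$ is invertible for $\lambda$ near $\lambda_0$, with a $C^\alpha$ inverse.

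It follows that $A(\lambda)$ is invertible in a punctured neighborhood of $\lambda_0$. There $\theta(\xi)=M\tilde A(|\xi|)^{-1}\tilde\theta(\xi)$, and the right side is $C^\alpha$ across the sphere $|\xi|=\lambda_0$. Thus the compact set $\cN$ is discrete, hence finite, and $\theta$ extends to a locally $C^\alpha$ function on $\R^n\setminus\{0\}$. This gives \eqref{theta} for $L$ in compact subsets of $(0,\infty)$, and Lemma~\ref{lem:ends} covers the remaining $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence and completeness were noted before Proposition~\ref{prop:kernel}. Since $H\geq cH_0$, every eigenvalue of $H$ is positive. By Lemma~\ref{lem:canc} iii) and Proposition~\ref{prop:trap}, the eigenvalues have finite total multiplicity.

Let $\mathcal I$ be a compact interval in $(0,\infty)\setminus E(\cN)$. The resolvent identity gives $(I+\cB(\tau)M)TR(\tau)T^*=\cB(\tau)$, so $TR(\tau)T^*$ is bounded for $\operatorname{Re}\tau\in\mathcal I$ and small $\operatorname{Im}\tau>0$. By Stone's formula, the spectral measure of each vector $T^*F$ has a bounded density in the interior of $\mathcal I$. These vectors are dense because $T$ is injective. The singular part of the spectral measure of $H$ is therefore carried by the finite set $\{0\}\cup E(\cN)$, which proves i).

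Part ii) follows from Propositions~\ref{prop:kernel} and~\ref{prop:trap}. By Schur's test, $W_\pm-I$ and $W_\pm^*-I$ map $L^p$ boundedly into $W^{k,p}$ for all $k$ and all $1\leq p\leq\infty$. This gives iii).
\end{proof}

\section{Integral estimates}\label{sec:int}

By \eqref{E}, the functions $E_L(r)=E(Lr)/E(L)$ and $1/E_L'(r)$ are bounded, with all their derivatives, on compact subsets of $(0,\infty)$, uniformly in $L>0$.

\subsection{Proof of Lemma~\ref{lem:B}}

We use the Plemelj--Privalov theorem \cite{Mus} in the following form. Let $\gamma>0$ be a noninteger, and let $F\in C^\gamma(\R)$ be supported in a fixed compact interval. Then $\int F(s)(s-\tau)^{-1}ds$ extends to a $C^\gamma$ function on $\operatorname{Im}\tau\geq0$, with norm $\les\|F\|_{C^\gamma}$. For real $\tau$ its value is the principal value integral plus $i\pi F(\tau)$. The statement extends to Banach space valued $F$, by applying linear functionals.

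Let $\rho_J(r)=\chi(r/J)\rho(r)$, and let $\cB_J$ and $B_J$ be the corresponding parts of $\cB$ and $B$. By \eqref{theta0}, $\|\rho_J\|_{\alpha+1,J}\les J^{n-1}E(J)e^{-cJ}$. We claim that
\begin{equation}\label{BJ}
\|B_J\|_{\alpha+1,L}\les J^ne^{-cJ}\frac{E(J)}{E(J)+E(L)} .
\end{equation}

First suppose that $J/L\notin[\frac1{16},16]$. For $r$ in the support of $\rho_J$ and $\frac L2\leq\lambda\leq2L$, the ratio $r/\lambda$ lies outside $[\frac14,4]$. Hence $|E(r)-E(\lambda)|\approx E(J)+E(L)$, and \eqref{BJ} follows by differentiating under the integral. The same bound on the denominator shows that the sum of these $\cB_J$ is analytic near $\tau=E(L)$.

For the remaining $J$, the substitution $s=E_L(r/L)$ gives
$$
\cB_J(\tau)=\frac L{E(L)}\int\frac{\tilde\rho_J(s)}{s-\tau/E(L)}\,ds .
$$
Here $\tilde\rho_J$ is supported in a fixed compact interval, and its $C^{\alpha+1}$ norm is $\les J^{n-1}E(J)e^{-cJ}$. The Plemelj--Privalov theorem gives \eqref{BJ}, the continuous extension of $\cB$ and $\cB'$, and the formula for $\operatorname{Im}B$.

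Since $\sum_JJ^ne^{-cJ}<\infty$, summing \eqref{BJ} bounds $\|B\|_{\alpha+1,L}$ uniformly. Each $B_J(\lambda)$ tends to $0$ as $\lambda\to\infty$ and to $\int\rho_J/E\,dr$ as $\lambda\to0$, so the two limits follow by dominated convergence. Finally, $B(\lambda)$ is a norm limit of the compact operators $TR_0(\tau)T^*$. \qed

\subsection{Proof of Lemma~\ref{lem:k}}

Suppose first that $J/L\notin[\frac1{32},32]$. Put $\xi=J\xi'$ and $\eta=L\eta'$. On the support of the integrand, $|\xi|/|\eta|\notin(\frac14,4)$. Hence the function
$$
\frac1{E(J|\xi'|)-E(L|\eta'|)}\cdot\frac{J|\xi'|-L|\eta'|}{J|\xi'|-L|\eta'|-i\eps}
$$
and all its derivatives in $(\xi',\eta')$ are $O((E(J)+E(L))^{-1})$, uniformly in $\eps$. Integration by parts gives the stated bound, and the limit in $\eps$ clearly exists.

Now let $\frac1{32}\leq J/L\leq32$. Rescaling both frequencies by $L$ produces the factor $L^{2n}/E(L)$ and replaces $(x,y,E,\eps)$ by $(Lx,Ly,E_L,\eps/L)$. So we may assume $L=1$. The asymptotics of Bessel functions \cite[Chapter VIII]{St} give
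\begin{equation}\label{bessel}
\int_{S^{n-1}}e^{ix\cdot\omega}d\omega=\sum_\pm e^{\pm i|x|}\Psi_\pm(|x|),\qquad|\Psi_\pm^{(j)}(s)|\les\la s\ra^{\frac{1-n}2-j},
\end{equation}
with $\Psi_\pm=1$ when $n=1$. In polar coordinates, $k^\eps_{J,1}$ is therefore a sum of four integrals
$$
\iint\frac{e^{i(\delta r|x|+\delta'\lambda|y|)}}{r-\lambda-i\eps}\,\Gamma(r,\lambda)\,dr\,d\lambda,\qquad\delta,\delta'\in\{1,-1\}.
$$
Each $\Gamma$ is supported in a fixed compact subset of $(0,\infty)^2$. It and all its derivatives in $(r,\lambda)$ are $O(\la x\ra^{\frac{1-n}2}\la y\ra^{\frac{1-n}2})$.

Substitute $r=\lambda+t$ and integrate in $\lambda$ first. The integral becomes
$$
\int\frac{e^{i\delta t|x|}}{t-i\eps}\,\Gamma_1(t)\,dt,\qquad\Gamma_1(t)=\int e^{i\lambda(\delta|x|+\delta'|y|)}\Gamma(\lambda+t,\lambda)\,d\lambda .
$$
The function $\Gamma_1$ is supported in a fixed interval. Integration by parts in $\lambda$ gives
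$$
|\Gamma_1(t)|+|\Gamma_1''(t)|\les\la x\ra^{\frac{1-n}2}\la y\ra^{\frac{1-n}2}\la|x|-|y|\ra^{-N},
$$
so $\|\hat\Gamma_1\|_{L^1}$ obeys the same bound. Since $(t-i\eps)^{-1}=i\int_0^\infty e^{-ist-\eps s}ds$, the integral in $t$ is $O(\|\hat\Gamma_1\|_{L^1})$ and converges as $\eps\to0^+$. This proves the pointwise estimates.

For admissibility take $N=n+1$. In the first case, integration in $x$ or $y$ contributes a factor $J^{-n}$ or $L^{-n}$. In the second case, after rescaling,
$$
\int_{\R^n}\frac{dx}{\la x\ra^{\frac{n-1}2}\la y\ra^{\frac{n-1}2}\la|x|-|y|\ra^{n+1}}
\les\int_0^\infty\Big(\frac{\la r\ra}{\la y\ra}\Big)^{\frac{n-1}2}\frac{dr}{\la r-|y|\ra^{n+1}}\les1,
$$
because $\la r\ra\les\la y\ra\la r-|y|\ra$. The integral in $y$ is symmetric. \qed

\section{Completing the dispersive estimates}\label{sec:disp}

We now prove Corollary~\ref{cor:disp}. By Theorem~\ref{thm:main}, $W_\pm$ is bounded on every $L^r$, and $W_\pm^*$ is bounded on $W^{n,1}$ and, by interpolation, on $H^s$ for $s\geq0$. By \eqref{intertwine} it suffices to prove the estimates for $H_0$. We claim no novelty for these, compare \cite{MG,DDT,Mel}, and only derive the form that we stated.

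Let $I_L(t,x)$ be the convolution kernel of $e^{it\sqrt{H_0}}\chi(|D|/L)$. For $\sigma=0$,
\begin{equation}\label{flat}
\|I_L(t,\cdot)\|_{L^\infty}\les|t|^{-\frac n2}
\begin{cases}
L^{\frac n2-1}\la L\ra^{\frac n4+1}&\text{if }h<\infty,\\
L^{\frac{3n}4}&\text{if }h=\infty.
\end{cases}
\end{equation}
The first bound is Theorem~1 of \cite{DDT}, after rescaling to $g=h=1$. The second follows from scaling and stationary phase, since the Hessian of $|\xi|^{1/2}$ is nondegenerate.

For $n\geq2$, both bounds are $\les|t|^{-n/2}\la L\ra^{3n/4}$. The $TT^*$ argument \cite{KT} then gives ii) for each dyadic piece, with constant $\la L\ra^{3/(2q)}$. The Littlewood--Paley inequality sums the pieces, since $q\geq2$ and $2\leq r<\infty$.

For i), we may assume $t\geq1$. We have $\|\tilde\chi(|D|/L)f\|_{L^1}\les\la L\ra^{-n}\|f\|_{W^{n,1}}$. By \eqref{flat}, the frequencies $L\geq L_0$ contribute $O(t^{-n/2})$ for any fixed $L_0>0$. So do the low frequencies if $h=\infty$ or $n\geq3$. If $h<\infty$ and $n=1$, the trivial bound $|I_L|\les L$ gives
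$$
\sum_{L<L_0}|I_L(t,x)|\les\sum_L\min\big(L,(tL)^{-1/2}\big)\les t^{-1/3}.
$$

It remains to show that $\sum_{L<L_0}|I_L(t,x)|\les t^{-1}$ when $h<\infty$ and $n=2$. Let $\nu=\sqrt E$ and $c_0=\sqrt{gh}$. If $L_0$ is small, then $c_0-\nu'(r)\approx r^2$ and $|\nu''(r)|\les r$ for $r\leq2L_0$. By \eqref{bessel}, $I_L$ is a constant multiple of the sum of the two integrals
$$
\int e^{i(t\nu(r)\pm r|x|)}\Psi_\pm(r|x|)\chi(r/L)\,r\,dr .
$$
If the sign is $+$, or if $|x|\leq c_0t/2$, the derivative of the phase is $\gtrsim t$. One integration by parts gives $O(L/t)$, which is summable.

In the remaining case the integral is trivially $O(t^{-1/2}L^{3/2})$, and the sum over $L\leq t^{-1/3}$ is $O(t^{-1})$. There are boundedly many $L$ with $L^2\approx c_0-|x|/t$, and for these \eqref{flat} gives $|I_L|\les t^{-1}$. For all other $L$ we have $|t\nu'(r)-|x||\gtrsim tL^2$ on the support of the integrand. One integration by parts gives $O(t^{-3/2}L^{-3/2})$, and the sum over $L>t^{-1/3}$ is again $O(t^{-1})$. This proves Corollary~\ref{cor:disp}. \qed

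\end{document}
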